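\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\RR}{\mathbb{R}} \newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}} \newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ggo}{\mathfrak{g}} \newcommand{\ngo}{\mathfrak{n}}
\newcommand{\zon}{\mathcal{Z}}
\newcommand{\Ad}{\operatorname{Ad}} \newcommand{\ad}{\operatorname{ad}}
\newcommand{\Aut}{\operatorname{Aut}} \newcommand{\spr}{\operatorname{sp}}
\newcommand{\ent}{\operatorname{e}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[The entropy conjecture on solvmanifolds]{The entropy conjecture for continuous maps on solvmanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

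\begin{document}

\begin{abstract}
Katok conjectured in 1977 that the topological entropy of a continuous self-map of a closed manifold covered by $\RR^n$ is at least the logarithm of its spectral radius on homology. This is known for tori and infranilmanifolds. We prove it for every closed aspherical manifold with virtually solvable fundamental group, and in particular for all infrasolvmanifolds.

We also compute the least entropy in the homotopy class of a map of a solvmanifold induced by an automorphism. It is attained by an affine map, and it can be positive even when homology and periodic points detect nothing. Both results come from a theorem on weighted fillings in solvable Lie groups, which involves no dynamics and is proved in a separate section.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

A continuous self-map $f$ of a closed manifold $M$ has a {\it topological entropy} $h(f)$, which measures the growth of the number of distinguishable orbits, and a {\it spectral radius} $\spr(f)$, the largest modulus of an eigenvalue of $f_*$ on $H_*(M;\RR)$. M. Shub \cite{Sh} proposed the inequality
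\begin{equation}\label{EC}
h(f)\geq\log\spr(f)
\end{equation}
for differentiable maps, and Y. Yomdin \cite{Yo} proved it in class $C^\infty$. For continuous maps it holds for the eigenvalues on $H_1$, by A. Manning \cite{Ma}, but it fails on the $2$-sphere. A. Katok \cite{Ka} conjectured that (\ref{EC}) holds for all continuous maps when the universal cover of $M$ is homeomorphic to $\RR^n$. This was proved for tori by M. Misiurewicz and F. Przytycki \cite{MiP}, and for nilmanifolds and infranilmanifolds by W. Marzantowicz and F. Przytycki \cite{MP1,MP2}. The closest result we know beyond these is due to A. Fel'shtyn and J. B. Lee \cite{FL}. They treat infrasolvmanifolds of type (R) when the linearization of $f$ does not have the eigenvalue $1$, using the bound of N. Ivanov \cite{Iv} by Nielsen numbers.

Solvmanifolds present a difficulty which is absent in the nilpotent case. Let $\Gamma$ be a lattice in a simply connected solvable Lie group $G$, and let $\Phi$ be an automorphism of $G$ with $\Phi(\Gamma)\subset\Gamma$. The {\it affine maps}
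\begin{equation}\label{affine}
f_g:\Gamma\backslash G\longrightarrow\Gamma\backslash G,\qquad f_g(\Gamma x)=\Gamma\Phi(x)g,\qquad g\in G,
\end{equation}
are all homotopic, but their entropies depend on $g$. If $G$ is not nilpotent, then a power of $\Phi$ has the eigenvalue $1$, and there may be maps without periodic points in the homotopy class. The growth of $\Phi$ on $\Gamma$ may be only linear, because the nilradical is distorted. Moreover, an arbitrary continuous map is free to move different orbits in different directions of $G/[G,G]$.

Our point of view resembles that of J. Lauret and C. Will \cite{LW} on Anosov Lie algebras. They replace a map by an automorphism of a Lie algebra, and decide what the map can do from the multiplicative relations among the eigenvalues, which in their case are algebraic units. We consider $\Phi$ and $\Ad(G)$ simultaneously. The logarithms of the moduli of their eigenvalues are linear functionals $w_1,\dots,w_n$ on the group $G\rtimes\RR$ which suspends $\Phi$, and they span a polytope
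$$
\zon=[0,1]w_1+\dots+[0,1]w_n.
$$
An eigenvalue on homology is a product of eigenvalues of $\Phi$ such that the corresponding product for $\Ad(\Gamma)$ equals $1$. It therefore gives a point of $\zon$ on the ray of functionals vanishing on $G$. We show that the entropy of any continuous map in the homotopy class is at least the length of the part of this ray which lies in $\zon$.

In this way we prove (\ref{EC}) for all continuous maps on closed aspherical manifolds with virtually solvable fundamental group (Theorem \ref{main} and Corollary \ref{solvable}). No assumption is made on the map or on the type of the solvable group. We do not settle Katok's conjecture for other fundamental groups. We also prove that one of the maps (\ref{affine}) has the least entropy in its homotopy class (Theorem \ref{minimal}). The construction of lattices from units given in \cite{LW} provides examples, some of which are listed in Table \ref{examples}. In particular, the positive minimal entropies of homotopy classes on $4$-dimensional solvmanifolds accumulate at $0$.

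The proof is organized as follows. In Section \ref{fill} we consider chains modulo $2$ in a solvable Lie group, with a simplex at $x$ counted with weight $e^{\mu(x)}$. We prove that a linear filling inequality is impossible when $\mu\in\zon$. A scaling argument moves $\mu$ to a face of $\zon$, and a slicing argument then passes to the subgroup attached to that face, so that we can use induction. In Section \ref{maps} we show that a map of small entropy produces such a filling inequality. Reduction modulo $2$ is what allows this, since entropy controls the size of the support of a chain but not its multiplicities. The main results follow in Sections \ref{least} and \ref{conj}.

Some ingredients have known antecedents. Counting fundamental domains in the universal cover goes back to \cite{Ma,Bo2}. Our weighted chain complexes are close in spirit to those of Bieri and Renz \cite{BR} and to the $L^p$-cohomology studied by Pansu \cite{Pa}, and the slicing argument is a coarse analogue of hyperbolic localization \cite{Br}.

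\section{Weighted fillings in solvable Lie groups}\label{fill}

Let $G$ be a connected, simply connected solvable Lie group with Lie algebra $\ggo$, endowed with a left invariant Riemannian metric. We write $B_\rho$ for the closed ball of radius $\rho$ about the identity. All homomorphisms $G\to\RR$ are continuous, and are identified with their differentials. By Lie's theorem, $\Ad(G)$ is triangular in some basis of $\ggo\otimes\CC$.

\begin{definition}
The {\it weights} $w_1,\dots,w_n:G\to\RR$ are the logarithms of the moduli of the diagonal entries of $\Ad$. The {\it zonotope} of $G$ is
$$
\zon(G)=\Big\{\sum\theta_iw_i:\ 0\leq\theta_i\leq1\Big\}.
$$
\end{definition}

Fix a {\it net} $X\subset G$, that is, a maximal $1$-separated subset. A $k$-{\it simplex} is a tuple $\sigma=(x_0,\dots,x_k)$ of points of $X$. A {\it chain of scale $R$} is a possibly infinite sum, with coefficients in $\FF_2$, of $k$-simplices of diameter at most $R$. The usual boundary $\partial$ is defined on these chains, and every $0$-chain is regarded as a cycle. For a homomorphism $\mu:G\to\RR$ we put $\mu(\sigma)=\mu(x_0)$ and
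$$
\|c\|_\mu=\sum_{\sigma\in c}e^{\mu(\sigma)}.
$$
Unless otherwise stated, the letter $C$ and the word `bounded' refer to constants which depend on the degree, the scale and the fixed data, but not on the chain.

We have $\|\partial c\|_\mu\leq C\|c\|_\mu$. A series of chains of a common scale with summable norms defines a chain, because each simplex occurs only finitely often. Since a point is a vertex of boundedly many simplices of a given degree and scale, and the coefficients are $0$ or $1$, we also have
\begin{equation}\label{support}
\|c\|_\mu\leq C\sum_{x\ \text{vertex of}\ c}e^{\mu(x)}.
\end{equation}

\begin{definition}\label{acyclic}
We say that $\mu$ is {\it acyclic} for $G$ (and $X$) if for all $k,R$ there exist $R',C$ such that every $k$-cycle $z$ of scale $R$ and finite norm is the boundary of a chain $b$ of scale $R'$ with $\|b\|_\mu\leq C\|z\|_\mu$.
\end{definition}

By summing a geometric series, it is enough to show for each $R\geq3$ that every such $z$ can be written as
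\begin{equation}\label{half}
z=\partial b+z',\qquad \|b\|_\mu\leq C\|z\|_\mu,\qquad \|z'\|_\mu\leq\tfrac12\|z\|_\mu,
\end{equation}
with $b$ of bounded scale and $z'$ of scale $R$.

\begin{lemma}\label{cone}
Let $\mathcal K$ be a set of simplices of bounded degree and scale which is closed under taking faces. Let $T$ be a chain map defined on $\mathcal K$, such that $T\sigma$ lies within bounded distance of $\sigma$ and $Tx$ has an odd number of points for each vertex $x$. Then there are chains $J\sigma$, within bounded distance of $\sigma$, such that $\sigma+T\sigma=\partial J\sigma+J\partial\sigma$. In particular $\|Jc\|_\mu\leq C\|c\|_\mu$.
\end{lemma}

\begin{proof}
By induction on the degree, $\sigma+T\sigma+J\partial\sigma$ is a finite reduced cycle within bounded distance of $\sigma$. Let $J\sigma$ be its cone with apex $x_0$. The estimate follows from (\ref{support}).
\end{proof}

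We need to pass between these chains and singular chains. Choose a diffeomorphism $\psi:G\to\RR^n$ with $\psi(e)=0$, and join $x$ to $x'$ by the path
\begin{equation}\label{path}
t\longmapsto x\,\psi^{-1}\big(t\,\psi(x^{-1}x')\big),\qquad 0\leq t\leq1.
\end{equation}
The {\it straight simplex} $[x_0,\dots,x_k]$ is the singular simplex obtained by coning $[x_1,\dots,x_k]$ from $x_0$ along these paths. The construction commutes with taking faces and with left translations. Straight simplices of bounded degree and scale are uniformly Lipschitz.

In the opposite direction, fix a map $G\to X$ which moves points by at most $1$. Given a family of singular simplices closed under taking faces, subdivide all of them barycentrically the same number of times, so that all pieces have diameter at most $1$. Then apply the map $G\to X$ to the vertices of the pieces. This defines a chain map $V$ with values in chains of scale $3$. It is available for any finite family, and for any equicontinuous family of bounded degree.

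\begin{lemma}\label{push}
Let $F:G\to G$ be uniformly continuous and at bounded distance from the identity. For given $k,R$ there is a chain map $T_F$, from chains of degree at most $k$ and scale $R$ to chains of scale $3$, such that the vertices of $T_F\sigma$ lie within distance $1$ of $F([\sigma])$. Every $k$-cycle $z$ of scale $R$ and finite norm satisfies $z=T_Fz+\partial b$, where $b$ has bounded scale and $\|b\|_\mu,\|T_Fz\|_\mu\leq C\|z\|_\mu$. Here the bounds may depend on $F$.
\end{lemma}

\begin{proof}
Put $T_F\sigma=V(F\circ[\sigma])$ and apply Lemma \ref{cone}.
\end{proof}

We now prove that acyclicity is preserved by two operations.

\begin{proposition}\label{scaling}
If $\mu$ is acyclic for $G$, then so is $t\mu$ for every $t\geq1$.
\end{proposition}

\begin{proof}
Fix $k$ and $R$. By induction on the degree, we choose for each simplex $\sigma$ of scale $R$ and degree at most $k$ a chain $H\sigma$ of bounded scale such that
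$$
\partial H\sigma=\sigma+H\partial\sigma,\qquad \|H\sigma\|_\mu\leq Ce^{\mu(\sigma)}.
$$
This is possible because $\sigma+H\partial\sigma$ is a cycle of bounded scale whose norm is at most a constant times $e^{\mu(\sigma)}$. Since $t\geq1$,
$$
\|H\sigma\|_{t\mu}=\sum_{\sigma'\in H\sigma}e^{t\mu(\sigma')}\leq\|H\sigma\|_\mu^t\leq C^te^{t\mu(\sigma)}.
$$
So for a $k$-cycle $z$ with $\|z\|_{t\mu}<\infty$, the series $Hz=\sum_{\sigma\in z}H\sigma$ converges, $\|Hz\|_{t\mu}\leq C^t\|z\|_{t\mu}$ and $\partial Hz=z$.
\end{proof}

For the second operation, fix $\tau\in\ggo$ and write $\ggo=\ngo^+\oplus\ggo^0\oplus\ngo^-$ according to the sign of the real parts of the eigenvalues of $\ad\tau$. These are subalgebras, $\ggo^0$ contains $\tau$ and normalizes $\ngo^\pm$, and $\ngo^\pm$ lie in the nilpotent ideal $[\ggo,\ggo]$. The corresponding subgroups $N^+,G^0,N^-$ are closed and simply connected. The product map
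$$
N^+\times G^0\times N^-\longrightarrow G
$$
is a diffeomorphism. Indeed, the analogous statement for the nilpotent group $[G,G]$ follows by induction on its central series, and $G=[G,G]G^0$.

Put $P=G^0N^-$. Let $p:P\to G^0$ be the quotient homomorphism and $\pi:G\to G/P=N^+$ the projection. The weights of $G^0$ are the restrictions of those $w_i$ with $w_i(\tau)=0$. Define
$$
w^+=\sum_{w_i(\tau)>0}w_i.
$$
The action of $g\in G$ on $G/P$ multiplies the Haar measure $|\cdot|$ of $N^+$ by $e^{w^+(g)}$. For $g\in G^0$ this number is the determinant of $\Ad(g)$ on $\ngo^+$, and the nilpotent group $[G,G]$ acts transitively on $G/P$ preserving the measure. Hence
\begin{equation}\label{shadow}
|\pi(gB_\rho)|=e^{w^+(g)}|\pi(B_\rho)|.
\end{equation}

\begin{proposition}\label{local}
Assume $\ngo^+\neq0$. If $\mu$ is acyclic for $G$, then the restriction of $\nu=\mu-w^+$ is acyclic for $G^0$, with respect to any net $X^0\subset G^0$.
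\end{proposition}

\begin{proof}
Let $d=\dim N^+$. We shall thicken a cycle of $G^0$ along a large box of $N^+$, fill the result in $G$, and intersect the filling with a well chosen coset $yP$.

\medskip\noindent{\it Slicing.} Discard the null set of points $y\in N^+$ which lie in the projection of a straight $(d-1)$-simplex with vertices in $X$. For any other $y$, let $\omega_y(x_0,\dots,x_d)$ be the class of $\pi\circ[x_0,\dots,x_d]$ in $H_d(N^+,N^+\setminus\{y\};\FF_2)=\FF_2$. Then $\omega_y$ is a cocycle.

For $x\in X$ choose a point $yq\in yP$ nearest to $x$, and a point $\kappa_yx\in X^0$ within distance $1$ of $p(q)$. Define
$$
S_y(x_0,\dots,x_j)=\omega_y(x_0,\dots,x_d)\,(\kappa_yx_d,\dots,\kappa_yx_j)
$$
for $j\geq d$, and $S_y=0$ in lower degrees. This is the cap product with a cocycle followed by a map on vertices, so it commutes with $\partial$.

If $S_y\sigma\neq0$ then $[\sigma]$ meets $yP$, so the vertices of $\sigma$ are at bounded distance from $yP$. As $P$ is closed and $p$ is a homomorphism, $S_y\sigma$ has bounded scale. As $\nu$ vanishes on $N^\pm$, the difference $\nu(S_y\sigma)-\nu(\sigma)$ is bounded. These bounds do not depend on $y$. Thus, for a chain $b$ in $G$,
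\begin{equation}\label{slice}
\|S_yb\|_\nu\leq CM_b(y),\qquad\text{where}\quad M_b(y)=\sum_{\sigma\in b,\ y\in\pi([\sigma])}e^{\nu(\sigma)}.
\end{equation}
When $M_b(y)<\infty$, all the series involved converge and $\partial S_yb=S_y\partial b$. By (\ref{shadow}),
\begin{equation}\label{average}
\int_{N^+}M_b(y)\,dy\leq C\|b\|_\mu.
\end{equation}

\medskip\noindent{\it Thickening.} Let $z\neq0$ be a $k$-cycle in $G^0$ of scale $R\geq3$ and finite norm, and let $0<\delta<\|z\|_\nu/4$. No constant below depends on $z$ or $\delta$. Choose a finite part $c$ of $z$ with $\|z+c\|_\nu\leq\delta$. Then $\|\partial c\|_\nu\leq C\delta$. Let $\mathcal K$ be the finite set of all faces of simplices of $c$, including these simplices.

For a box $Q\subset N^+$ in exponential coordinates, viewed as a singular $d$-chain, and for $\sigma\in\mathcal K$, put
$$
L\sigma=V(Q\times[\sigma]),\qquad L'\sigma=V(\partial Q\times[\sigma]).
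$$
Here $[\sigma]$ is the straight simplex in $G^0$, and cross products are mapped to $G$ by multiplication. We have $\partial L=L\partial+L'$.

There is $\rho$, depending only on $k$ and $R$, with the following property. If $g$ is the first vertex of $\sigma$, then the straight simplices of $L\sigma$ lie in $QgB_\rho$, and those of $L'\sigma$ lie in $(\partial Q)gB_\rho$. We may require the same of the homotopies, along the paths (\ref{path}), from the subdivided singular chains to these straight simplices.

Let $K\subset N^+$ be the union of the compact sets $\pi(gB_{\rho+1})$ over the vertices $g$ of $c$. Since $N^+$ is nilpotent, we can choose $Q$ so that
\begin{equation}\label{folner}
|QK|\leq2|Q|,\qquad |(\partial Q)K|\leq\delta|Q|/\|z\|_\nu.
\end{equation}
For instance, take sides of length $r^j$ in the $j$-th layer of the descending central series, with $r$ large.

For a compact $E\subset N^+$, the set $EgB_{\rho+1}$ is contained in $g(g^{-1}EKg)P_0$, where $P_0$ is a fixed compact subset of $P$. Its left Haar measure is thus at most $Ce^{-w^+(g)}|EK|$, and this also bounds the number of points of $X$ in $EgB_\rho$. The function $\mu-\mu(g)$ is bounded on this set. By (\ref{support}) and (\ref{folner}),
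$$
\|Lc\|_\mu\leq C|Q|\,\|z\|_\nu,\qquad \|\partial Lc\|_\mu\leq\|L\partial c\|_\mu+\|L'c\|_\mu\leq C|Q|\,\delta.
$$

\medskip\noindent{\it Filling.} Applying the acyclicity of $\mu$ twice, we get chains $b_1,b_2$ of bounded scale with
$$
\partial b_1=\partial Lc,\quad \|b_1\|_\mu\leq C|Q|\,\delta,\qquad \partial b_2=Lc+b_1,\quad \|b_2\|_\mu\leq C|Q|\,\|z\|_\nu.
$$
The set $Q\setminus(\partial Q)K$ has measure at least $\frac34|Q|$. By (\ref{average}) and Markov's inequality, it contains a point $y$, outside the discarded null set, such that
\begin{equation}\label{goody}
M_{b_1}(y)\leq C\delta,\qquad M_{b_2}(y)\leq C\|z\|_\nu.
\end{equation}

We claim that $T=S_yL$ satisfies the hypotheses of Lemma \ref{cone} on $\mathcal K$. First, the straight simplices of $L'\sigma$ project into $(\partial Q)K$, which does not contain $y$. So $S_yL'=0$ and $T$ is a chain map.

Secondly, let $x$ be a vertex of a simplex of $L\sigma$ with nonzero slice. The point $yq$ chosen for $x$ has the form $ugb$, with $u\in N^+$, $g$ the first vertex of $\sigma$, and $b=b^+b^0b^-$ bounded. From
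$$
yq=(ugb^+g^{-1})(gb^0)b^-
$$
we get $p(q)=gb^0$. So $T\sigma$ lies within bounded distance of $\sigma$.

Finally, for a vertex $g$, the parity of $Tg$ is the class in $H_d(N^+,N^+\setminus\{y\};\FF_2)$ of the projection of the straightened chain $Lg$. The homotopy mentioned above deforms this projection to a subdivision of $Q$, keeping the boundary in $(\partial Q)K$. As $y$ is an interior point of $Q$, the class equals $1$. This proves the claim.

We now have $c+Tc=\partial Jc+J\partial c$ and $Tc+S_yb_1=\partial S_yb_2$. Therefore
$$
z=\partial(Jc+S_yb_2)+z'',\qquad z''=(z+c)+J\partial c+S_yb_1.
$$
All these chains have bounded scale. By (\ref{slice}) and (\ref{goody}), $\|Jc+S_yb_2\|_\nu\leq C\|z\|_\nu$ and $\|z''\|_\nu\leq C\delta$. Lemma \ref{push}, with $F$ the identity of $G^0$, replaces $z''$ by a cycle $z'$ of scale $3$ and norm at most $C\delta$, up to the boundary of a chain of bounded scale and norm at most $C\delta$. For small $\delta$ this gives (\ref{half}).
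\end{proof}

\begin{theorem}\label{zonotope}
No element of $\zon(G)$ is acyclic for $G$.
\end{theorem}

\begin{proof}
We use induction on $\dim G$. Suppose that $\mu\in\zon(G)$ is acyclic. For $\mu=0$ the chains of finite norm are the finite ones, and a single point does not bound a finite chain. Hence $\mu\neq0$, and in particular $G$ is not trivial.

By Proposition \ref{scaling} we may replace $\mu$ by its largest multiple lying in $\zon(G)$. Since $\zon(G)$ is a finite intersection of closed half-spaces, there is $\tau\in\ggo$ such that $\mu(\tau)>0$ and $\mu$ maximizes evaluation at $\tau$ on $\zon(G)$. Write $\mu=\sum\theta_iw_i$ with $0\leq\theta_i\leq1$. Maximality forces $\theta_i=1$ if $w_i(\tau)>0$, and $\theta_i=0$ if $w_i(\tau)<0$. Thus $\ngo^+\neq0$, and
$$
\mu-w^+=\sum_{w_i(\tau)=0}\theta_iw_i
$$
restricts to an element of $\zon(G^0)$. It is acyclic by Proposition \ref{local}. As $\dim G^0<\dim G$, this contradicts the inductive hypothesis.
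\end{proof}

\section{Continuous maps and Lie algebras}\label{maps}

For a linear map $\Psi$ with eigenvalues $\lambda_1,\dots,\lambda_n$, put $\ent(\Psi)=\sum_{|\lambda_i|>1}\log|\lambda_i|$. We identify $\Aut(G)$ with $\Aut(\ggo)$, and write $t^+=\max\{t,0\}$.

\begin{definition}
For $\Phi\in\Aut(G)$ we set $m(\Phi)=\inf_{g\in G}\ent(\Ad(g)\Phi)$.
\end{definition}

Since $\Aut(\ggo)$ is a real algebraic group, the Zariski closure of the group generated by $\Phi$ is an abelian Lie group with finitely many components. So some power of $\Phi$ lies on a one-parameter subgroup.

In this section we assume that $\Phi=\Phi_1$ for a one-parameter subgroup $\Phi_t$, and that $\Gamma$ is a lattice of $G$ with $\Phi(\Gamma)\subset\Gamma$. Recall that $\Gamma$ is cocompact. Let $G'=G\rtimes\RR$ be the simply connected solvable group generated by $G$ and elements $a^t$ with $a^tga^{-t}=\Phi_t(g)$. Define $\chi:G'\to\RR$ by $\chi(ga^t)=t$. The weights of $G'$ are $0$ and the weights $w_1,\dots,w_n$ of its action on $\ggo$.

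\begin{lemma}\label{ray}
The infimum defining $m(\Phi)$ is attained. For $s\geq0$, we have $s\chi\in\zon(G')$ if and only if $s\leq m(\Phi)$.
\end{lemma}

\begin{proof}
We have $\ent(\Ad(g)\Phi)=\sum w_i(ga)^+$. As $\chi$ and the $w_i$ factor through the vector group $G'/[G',G']$,
$$
m(\Phi)=\inf\Big\{\sum w_i(\tau)^+:\ \tau\in\ggo',\ \chi(\tau)=1\Big\}.
$$
This is the infimum of a nonnegative convex piecewise linear function, so it is attained. The support function of $\zon(G')$ is $\tau\mapsto\sum w_i(\tau)^+$. Hence $s\chi\in\zon(G')$ if and only if $s\chi(\tau)\leq\sum w_i(\tau)^+$ for all $\tau$, and this is automatic when $\chi(\tau)\leq0$.
\end{proof}

We first locate the eigenvalues on homology.

\begin{proposition}\label{eigen}
Every eigenvalue $\lambda$ of $\Phi$ on $H_*(\Gamma;\CC)$ satisfies $|\lambda|\leq e^{m(\Phi)}$.
\end{proposition}

\begin{proof}
Let $N$ be the nilradical of $G$. By Mostow's theorem \cite[Chapter III]{Ra}, $\Gamma\cap N$ is a lattice of $N$, and $\Delta=\Gamma/(\Gamma\cap N)$ is a lattice of the vector group $G/N$. By Nomizu's theorem \cite{No}, $H_*(\Gamma\cap N;\CC)$ is naturally isomorphic to $H_*(\ngo_\CC)$. The Hochschild--Serre spectral sequence then shows that $\lambda$ is an eigenvalue on some $H_i(\Delta;H_j(\ngo_\CC))$.

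The $G'$-module $H_j(\ngo_\CC)$ is a subquotient of $\Lambda^j\ngo_\CC$. So it has an invariant flag with one-dimensional quotients $\CC_\xi$, where each character $\xi$ is the product of $j$ of the diagonal entries of $\Ad$ on $\ngo_\CC$. The space $H_i(\Delta;\CC_\xi)$ vanishes unless $\xi$ is trivial on $\Gamma$, in which case it equals $\Lambda^i(\ggo/\ngo)_\CC\otimes\CC_\xi$. As $G$ acts trivially on $\ggo/\ngo$, we obtain a set of indices $I$ such that $\sum_{I}w_i$ vanishes on $\Gamma$ and takes the value $\log|\lambda|$ at $a$. Since $\Gamma$ is cocompact, this sum vanishes on $G$. Thus
$$
(\log|\lambda|)\,\chi=\sum_{i\in I}w_i\in\zon(G'),
$$
and Lemma \ref{ray} applies.
\end{proof}

From now on, $Y$ denotes a connected aspherical space which is either a finite complex or a closed manifold, and $f:Y\to Y$ is continuous. We fix a lift $\tilde f$ to the universal cover $\tilde Y$. It defines an endomorphism $\varphi$ of the deck group $\Pi$ by $\tilde f\gamma=\varphi(\gamma)\tilde f$. The following lemma is well known (compare \cite{Ma,Bo2}).

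\begin{lemma}\label{count}
Let $E,D\subset\tilde Y$ be compact, with $\Pi D=\tilde Y$. Let $N_j$ be the least number of translates of $D$ needed to cover $\tilde f^j(E)$. Then $\limsup\frac1j\log N_j\leq h(f)$.
\end{lemma}

\begin{proof}
Choose a metric on $Y$ and an invariant metric on $\tilde Y$ such that the projection preserves distances smaller than some $\varepsilon_0$. Choose $\varepsilon<\varepsilon_0$ so that $\tilde f$ sends points at distance at most $\varepsilon$ to points at distance less than $\varepsilon_0$. If two points of $\tilde Y$ are $\varepsilon$-close and the orbits of their projections stay $\varepsilon$-close up to time $j$, then by induction their own orbits do so as well. Hence, for small $\varepsilon$, $N_j$ is at most a constant times the number of sets of diameter $\varepsilon$ in the metric $\max_{i\leq j}d(f^ix,f^ix')$ needed to cover $Y$.
\end{proof}

\begin{proposition}\label{entropy}
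Assume that there are homomorphisms $\alpha:\Gamma\to\Pi$ and $\beta:\Pi\to\Gamma$ and an integer $l\geq0$ such that
$$
\varphi\alpha=\alpha\Phi,\qquad \beta\varphi=\Phi\beta,\qquad \beta\alpha=\Phi^l|_\Gamma.
$$
Then $h(f)\geq m(\Phi)$.
\end{proposition}

\begin{proof}
Let $s>h(f)$. By Theorem \ref{zonotope} and Lemma \ref{ray}, it is enough to prove that $s\chi$ is acyclic for $G'$.

As $Y$ and $\Gamma\backslash G$ are aspherical, there are continuous maps $\hat\alpha:G\to\tilde Y$ and $\hat\beta:\tilde Y\to G$, equivariant with respect to $\alpha$ and $\beta$. For the same reason there are equivariant homotopies $U_t:\tilde Y\to G$ and $W_t:G\to\tilde Y$, $0\leq t\leq1$, with
$$
U_0=\Phi\hat\beta,\quad U_1=\hat\beta\tilde f,\qquad W_0=\hat\alpha\Phi,\quad W_1=\tilde f\hat\alpha.
$$
The group $G'$ is the union of the slabs
$$
\{a^iya^{-t}:\ y\in G,\ 0\leq t\leq1\},\qquad i\in\ZZ,
$$
glued by $a^iya^{-1}=a^{i-1}\Phi(y)$. For $j\geq1$ define $F_j:G'\to G'$ by
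$$
F_j(a^iya^{-t})=
\begin{cases}
a^{i-j-l}\,\Phi^{-1}\big(U_{2t}(\tilde f^j\hat\alpha y)\big)\,a^{-2t}, & 0\leq t\leq\frac12,\\[3pt]
a^{i-j-l-1}\,\hat\beta\big(\tilde f^jW_{2-2t}(y)\big), & \frac12\leq t\leq1.
\end{cases}
$$
At $t=\frac12$ both formulas give $a^{i-j-l-1}\hat\beta(\tilde f^{j+1}\hat\alpha y)$. At $t=1$ we get $a^{i-j-l-1}\hat\beta(\tilde f^j\hat\alpha\Phi y)$, which is the value assigned to $a^{i-1}\Phi(y)$. So $F_j$ is well defined and continuous.

Let $D_0\subset G$ be compact with $\Gamma D_0=G$, and let $\Omega=\{ya^{-t}:y\in D_0,\ 0\leq t\leq1\}$. The sets $a^i\gamma\Omega$, with $i\in\ZZ$ and $\gamma\in\Gamma$, cover $G'$, and a ball of given radius meets boundedly many of them. The relations between $\alpha,\beta,\varphi$ and $\Phi$ give
\begin{equation}\label{equivariant}
F_j(a^i\gamma x)=a^i\gamma F_j(x),\qquad x\in\Omega.
\end{equation}
Therefore $F_j$ is uniformly continuous and at bounded distance from the identity, with bounds depending on $j$.

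The bounds in this paragraph do not depend on $j$. Let $E\subset\tilde Y$ be a compact set containing $\hat\alpha(D_0)$ and all the $W_t(D_0)$, and let $N_j$ be as in Lemma \ref{count}. The maps $\Phi^{-1}U_t$ are at bounded distance from $\hat\beta$, since all of them are $\beta$-equivariant. So $F_j(\Omega)$ lies within bounded distance of
$$
a^{-j-l}\hat\beta(\tilde f^jE)\ \cup\ a^{-j-l-1}\hat\beta(\tilde f^jE).
$$
It is thus covered by $2N_j$ balls of bounded radius, on which $\chi+j$ is bounded. Fix $k$ and $R\geq3$. By (\ref{equivariant}) and (\ref{support}), the chain map of Lemma \ref{push} satisfies
$$
\|T_{F_j}\sigma\|_{s\chi}\leq CN_je^{-sj}e^{s\chi(\sigma)}
$$
for all $k$-simplices $\sigma$ of scale $R$.

By Lemma \ref{count} we can fix $j$ with $CN_je^{-sj}\leq\frac12$. Lemma \ref{push} then gives (\ref{half}), with $z'=T_{F_j}z$.
\end{proof}

\section{Minimal entropy on solvmanifolds}\label{least}

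We now drop the assumption that $\Phi$ lies on a one-parameter subgroup. The derivative of the affine map (\ref{affine}) in a left invariant frame is the constant matrix $\Ad(g^{-1})\Phi$, and by Bowen's formula \cite{Bo1},
\begin{equation}\label{bowen}
h(f_g)=\ent(\Ad(g^{-1})\Phi).
\end{equation}

\begin{theorem}\label{minimal}
Let $\Gamma$ be a lattice in a simply connected solvable Lie group $G$, and let $\Phi\in\Aut(G)$ satisfy $\Phi(\Gamma)\subset\Gamma$. The least entropy of a continuous self-map of $\Gamma\backslash G$ homotopic to the map induced by $\Phi$ is $m(\Phi)$. It is attained by one of the affine maps $f_g$.
\end{theorem}

\begin{proof}
Choose $r\geq1$ such that $\Phi^r$ lies on a one-parameter subgroup, and let $f$ be a map in the homotopy class. Proposition \ref{entropy}, with $\alpha$ and $\beta$ the identity, gives $rh(f)=h(f^r)\geq m(\Phi^r)$. By (\ref{bowen}), it remains to find $g$ with $r\ent(\Ad(g)\Phi)=m(\Phi^r)$. Such a $g$ also realizes $m(\Phi)$, since clearly $m(\Phi^r)\leq r\,m(\Phi)$.

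Let $\bar G$ be the quotient of $G$ by the common kernel of its weights, which is a vector group. The automorphism $\Phi$ permutes the weights, so it acts linearly on $\bar G$, and $\Phi^r$ acts trivially. The function $g\mapsto\ent(\Ad(g)\Phi^r)$ descends to a convex function on $\bar G$, which attains its minimum by Lemma \ref{ray}. It is $\Phi$-invariant, because $\Ad(\Phi g)\Phi^r$ is conjugate to $\Ad(g)\Phi^r$. By averaging, the minimum is attained at a $\Phi$-fixed vector $v$. Take $g\in G$ projecting to $v/r$. Then
$$
(\Ad(g)\Phi)^r=\Ad\big(g\,\Phi(g)\cdots\Phi^{r-1}(g)\big)\Phi^r,
$$
and the product on the right projects to $v$.
\end{proof}

\begin{remark}
If $G$ is of type (R), then every injective endomorphism of $\Gamma$ extends to an automorphism of $G$ by Saito's theorem \cite{Sa}. In that case Theorem \ref{minimal} covers all $\pi_1$-injective maps, and in particular all homeomorphisms.
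\end{remark}

To obtain examples we use the construction of \cite[Section 3]{LW}. Let $\ngo=\bigoplus_{j\geq1}\ngo_j$ be a graded rational Lie algebra, with a graded basis having integer structure constants, and put $q=\sum j\dim\ngo_j$. Let $K$ be a totally real field with embeddings $\sigma_1,\dots,\sigma_s$, and let $N$ be the simply connected group with Lie algebra $\ngo\otimes K\otimes\RR=(\ngo\otimes\RR)^s$. The span of the basis over the integers of $K$ generates a lattice $\Gamma_N$ of $N$. A unit $u$ of $K$ acts on $\ngo_j\otimes K$ by $u^j$, preserving $\Gamma_N$.

Take totally positive units $A$ and $B\neq1$. Then $\Gamma=\Gamma_N\rtimes_B\ZZ$ is a lattice in $G=N\rtimes\RR$, and $A$ defines an automorphism $\Phi$ which preserves $\Gamma$ and is the identity on $\RR$. With $a_i=\log\sigma_i(A)$ and $b_i=\log\sigma_i(B)$, we get
\begin{equation}\label{units}
m(\Phi)=q\,\min_{t\in\RR}\sum_{i=1}^s(a_i+tb_i)^+.
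\end{equation}
If $g\in G$ projects to an irrational number, then $f_g$ has no periodic points. So the Nielsen numbers of all iterates vanish.

\medskip\noindent{\bf Case $K$ quartic.} Assume that $K$ contains a quadratic field $K_0$, on which $\sigma_1=\sigma_2$. Take $A\in K_0$ with $\lambda=\sigma_1(A)>1$, and $B$ of norm $1$ over $K_0$. Then $b_1+b_2=0$, and (\ref{units}) gives $m(\Phi)=2q\log\lambda$. The fundamental class of the first two copies of $\ngo\otimes\RR$ is fixed by $B$, which acts semisimply, so it survives in the homology of $\Gamma$. It is multiplied by $\lambda^{2q}$ under $\Phi$. Thus (\ref{EC}) is sharp in this homotopy class.

\medskip\noindent{\bf Case $K$ cubic.} Take $\ngo=\QQ$ and multiplicatively independent $A,B$, with regulator $\mathcal R=|a_1b_2-a_2b_1|$. Since $\sum a_i=\sum b_i=0$, the sum in (\ref{units}) takes the value $\mathcal R/|b_i|$ at its breakpoint $t=-a_i/b_i$. Hence
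$$
m(\Phi)=\mathcal R/\max_i|b_i|>0,
$$
although $\Phi$ acts trivially on real homology. Replacing $B$ by $A^jB$ keeps $\mathcal R$ fixed and makes $m(\Phi)$ tend to $0$. This cannot happen for nilmanifolds of a fixed dimension, where $m(\Phi)$ is the logarithm of the Mahler measure of an integer polynomial of fixed degree.

\begin{table}[h]
$$
\begin{array}{ccccc}
\hline\hline
\ngo & K & \text{Dimension} & \log\spr & \text{Least entropy}\\
\hline
\QQ & \text{cubic} & 4 & 0 & \mathcal R/\max|b_i|\\
\QQ & \text{quartic} & 5 & 2\log\lambda & 2\log\lambda\\
\text{Heisenberg, }\dim 3 & \text{quartic} & 13 & 8\log\lambda & 8\log\lambda\\
\hline\hline
\end{array}
$$
\caption{Some homotopy classes in which all Nielsen numbers vanish.}\label{examples}
\end{table}

\section{The entropy conjecture}\label{conj}

For a group $\Lambda$, we denote by $\Lambda^{(e)}$ the subgroup generated by all $e$-th powers. It is mapped into itself by every endomorphism, and it has finite index if $\Lambda$ is virtually polycyclic. The following lemma is proved in the Appendix.

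\begin{lemma}\label{model}
Let $\varphi$ be an injective endomorphism of a torsion-free virtually polycyclic group $\Lambda$. Then there are $e,r\geq1$ such that $\Lambda^{(e)}$ is a lattice in a simply connected solvable Lie group $G$, and the restriction of $\varphi^r$ to $\Lambda^{(e)}$ extends to an automorphism of $G$.
\end{lemma}

\begin{theorem}\label{main}
Let $Y$ be a connected aspherical finite complex or closed manifold with virtually polycyclic fundamental group. Then $h(f)\geq\log\spr(f)$ for every continuous map $f:Y\to Y$.
\end{theorem}

\begin{proof}
The group $\Pi$ is torsion-free and satisfies the ascending chain condition on subgroups. So there is $l$ with $\ker\varphi^l=\ker\varphi^{l+1}$, and $\varphi$ restricts to an injective endomorphism of $\Lambda=\varphi^l(\Pi)$. Let $e,r$ and $G$ be given by Lemma \ref{model}. After replacing $r$ by a multiple, we may assume that the extension $\Phi$ of $\varphi^r$ lies on a one-parameter subgroup. Put $\Gamma=\Lambda^{(e)}=\varphi^l(\Pi^{(e)})$.

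The map $\tilde f^r$ descends to a self-map $f'$ of the finite cover $Y'=\Pi^{(e)}\backslash\tilde Y$. We have $h(f')=rh(f)$. We also have $\spr(f')\geq\spr(f)^r$, because the real homology of $Y'$ maps onto that of $Y$.

Let $\alpha:\Gamma\to\Pi^{(e)}$ be the inclusion and let $\beta=\varphi^{rl}:\Pi^{(e)}\to\Gamma$. These maps intertwine $\varphi^r$ and $\Phi$, and they satisfy $\beta\alpha=\Phi^l|_\Gamma$ and $\alpha\beta=(\varphi^r)^l$. Hence $f'$ on $H_*(Y';\CC)=H_*(\Pi^{(e)};\CC)$ and $\Phi$ on $H_*(\Gamma;\CC)$ have the same nonzero eigenvalues. By Propositions \ref{entropy} and \ref{eigen},
$$
rh(f)=h(f')\geq m(\Phi)\geq\log\spr(f')\geq r\log\spr(f).\qedhere
$$
\end{proof}

Solvable Poincar\'e duality groups are polycyclic \cite{Bi}, so we obtain the solvable case of Katok's conjecture.

\begin{corollary}\label{solvable}
Inequality {\rm(\ref{EC})} holds for every continuous self-map of a closed aspherical manifold with virtually solvable fundamental group. In particular, it holds on all compact solvmanifolds and infrasolvmanifolds.
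\end{corollary}

\section{Appendix: Algebraic hulls}

We recall here the facts needed for Lemma \ref{model}, following \cite[Chapter IV]{Ra} and \cite{Ba}. Let $\Lambda$ be a torsion-free virtually polycyclic group. An {\it algebraic hull} of $\Lambda$ is a linear algebraic $\QQ$-group $\mathbf H$ containing $\Lambda$ as a Zariski dense group of rational points, whose unipotent radical $\mathbf U$ contains its own centralizer and has dimension equal to the Hirsch length of $\Lambda$. We write $H,U$ for the groups of real points.

\begin{itemize}
\item[(i)] A hull exists, and any isomorphism between two such groups extends to a $\QQ$-isomorphism of their hulls. The Zariski closure in $\mathbf H$ of a subgroup of finite index of $\Lambda$ is a hull of that subgroup.
\item[(ii)] If $H=U\rtimes S$ is a Levi decomposition, then $\Lambda$ acts properly discontinuously and cocompactly on $H/S\simeq U$.
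\item[(iii)] For any linear representation of $\Lambda$, the unipotent radical of the Zariski closure of the image has dimension at most the Hirsch length of $\Lambda$.
\end{itemize}

It follows that every homomorphism $\Lambda\to\ZZ$ extends to an algebraic homomorphism from $\mathbf H$ to the additive group. Indeed, by (iii), the Zariski closure of its graph cannot contain the additive factor, so it is again a graph. Taking linear combinations, every homomorphism from $\Lambda$ to a finite-dimensional real vector space extends algebraically to $H$.

\begin{proof}[Proof of Lemma \ref{model}]
Choose $e$ such that $\Lambda^{(e)}$ lies in the identity component of the Lie group $H$ and has torsion-free image in $H/U$. We replace $\Lambda$ by $\Lambda^{(e)}$. Then $\mathbf H$ is connected and solvable, and $\mathbf S=\mathbf H/\mathbf U$ is a torus. Write $s:H\to S$ for the projection, and $\mathfrak s$ for the Lie algebra of $S$.

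The subgroup $\varphi(\Lambda)$ has the same Hirsch length as $\Lambda$. So it has finite index, and it is Zariski dense in $\mathbf H$. By (i), $\varphi$ extends to an automorphism $\Psi$ of $\mathbf H$. This automorphism permutes the finitely many characters of $\mathbf S$ which occur in the Lie algebra of $\mathbf U$. These generate the character group, because $\mathbf U$ contains its centralizer. Hence some power $\Psi^r$ induces the identity on $\mathbf S$.

The group $s(\Lambda)$ is free abelian and lies in the identity component of $S$, so it lifts homomorphically to $\mathfrak s$. Composing this lift with $s$, we get $\ell:\Lambda\to\mathfrak s$ with $\exp\ell=s$ and $\ell\varphi^r=\ell$. Extend $\ell$ algebraically to $H$. The extension vanishes on the Levi factor, and it satisfies $\ell\Psi^r=\ell$ by Zariski density. Therefore
$$
G=\{x\in H:\ s(x)=\exp\ell(x)\}=\{u\exp\ell(u):\ u\in U\}
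$$
is a closed solvable subgroup which contains $\Lambda$ and is invariant under $\Psi^r$. It is diffeomorphic to $U$ and acts simply transitively on $H/S$. By (ii), $\Lambda$ is a lattice in $G$.
\end{proof}

\end{document}
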